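\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{On near Hilbert and stable Fraïssé Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fraïssé Banach space; Mazur rotations problem; Gaussian random variables; Gurarij space}

\begin{abstract}
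  Nous obtenons deux énoncés de rigidité pour les espaces de Banach réels qui sont de Fraïssé~:
  \begin{enumerate}
  \item Un tel espace, s'il est de type $2-\eps$ et de cotype $2+\eps$ pour tout $\eps>0$, est isométrique à un espace de Hilbert.
    En particulier, toute norme de Fraïssé équivalente sur un espace de Hilbert est euclidienne.
  \item Les seuls espaces de Fraïssé stables séparables sont $\ell_2$ et l'espace de Gurarij.
  \end{enumerate}
  Le second résout, dans le cas réel, un problème de Ferenczi, Lopez-Abad, Mbombo et Todorcevic.

  \bigskip \noindent
  We obtain two rigidity statements for real Banach spaces which are Fraïssé:
  \begin{enumerate}
  \item If such a space has type $2-\eps$ and cotype $2+\eps$ for all $\eps>0$, then it is isometric to a Hilbert space.
    In particular, every equivalent Fraïssé norm on a Hilbert space is Euclidean.
  \item The only separable stable Fraïssé spaces are $\ell_2$ and the Gurarij space.
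  \end{enumerate}
  The second solves, for real scalars, a problem of Ferenczi, Lopez-Abad, Mbombo and Todorcevic.
\end{abstract}

\maketitle

\section*{Introduction}

It is an old question whether Hilbert space can be recognised by the abundance of its isometries.
Mazur's rotations problem asks whether a separable Banach space whose isometry group acts transitively on the unit sphere must be a Hilbert space, and its isometric part asks the same of a space already known to be isomorphic to one.
Both have multidimensional versions, in which unit vectors are replaced with isometric copies of a finite dimensional space.
We refer to the survey of Cabello Sánchez, Ferenczi and Randrianantoanina \cite{CFR}, and especially to its Section~4.

The multidimensional notion which concerns us here is that of a \emph{Fraïssé Banach space}, due to Ferenczi, Lopez-Abad, Mbombo and Todorcevic \cite{FLMT}.
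In such a space, every almost isometric embedding of a finite dimensional subspace is close to a global isometry, with a modulus depending only on the dimension.
Hilbert space and the Gurarij space are Fraïssé.
Building on work of Lusky \cite{Lusky}, it is proved in \cite{FLMT} that so is $L_p[0,1]$ for finite $p \neq 4,6,8,\ldots$, and no other separable example is known.
The notion and its variants were further studied by Ferenczi and Lopez-Abad \cite{FL}, by Cúth, de Rancourt and Doucha \cite{CRD}, and by Ferenczi and Rincón-Villamizar \cite{FR}, who prove that it amounts to approximate ultrahomogeneity together with $\aleph_0$-categoricity.

Two basic questions have remained unanswered.
The first is the isometric part of Mazur's problem in this setting: is every Fraïssé renorming of a Hilbert space Euclidean?
The positive results of this kind known to us assume some additional geometric structure.
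For instance, Randrianantoanina \cite{Ran} proves that a real almost transitive space with a $1$-complemented hyperplane is a Hilbert space.
The second question concerns \emph{stable} Fraïssé spaces, those for which the modulus does not even depend on the dimension.
(This property was studied by Lupini \cite{Lupini}, and is unrelated to model theoretic stability.)
Hilbert space and the Gurarij space are stable, and \cite[Problem~2.6]{FLMT} asks whether they are the only separable examples.

We answer both questions affirmatively for real spaces.
For the first, much less than an isomorphism is needed: a Fraïssé space in which no $\ell_p$ with $p \neq 2$ is finitely representable is isometric to a Hilbert space (Theorem~\ref{thm:NearHilbert}).
The second (Theorem~\ref{thm:Stable}) is then settled by excluding each such $\ell_p$ in turn.
Along the way we find that $L_4,L_6,\ldots$ admit no equivalent Fraïssé norm.
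Our method is to replace vectors with Gaussian random vectors and integrate the norm, which produces configurations with a large group of symmetries.
Anticommuting matrices then yield further symmetries, too many for a superreflexive space unless the configuration is degenerate.
The full classification of separable Fraïssé spaces \cite[Problem~2.9]{FLMT} is not achieved here, and neither do we treat complex scalars.

Section~\ref{sec:Ultrapowers} sets up the ultrapower in which we work.
In Section~\ref{sec:NonSuperreflexive} we dispose of spaces which are not superreflexive, using classical intersection properties of balls.
Section~\ref{sec:Isotropic} contains the Gaussian averaging procedure and the main technical lemma.
Near Hilbert spaces are treated in Section~\ref{sec:NearHilbert}, and stable ones in Section~\ref{sec:Stable}.

\section{Fraïssé spaces and their ultrapowers}
\label{sec:Ultrapowers}

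All spaces are real.
A \emph{$\delta$-embedding} is a linear map $T$ such that $(1+\delta)^{-1}\|x\| \leq \|Tx\| \leq (1+\delta)\|x\|$ for all $x$.
An \emph{embedding} is a $0$-embedding, and an \emph{automorphism} is an embedding of a space onto itself.
A space is \emph{Euclidean} if its norm comes from an inner product.

\begin{dfn}[{\cite[Definition~2.2]{FLMT}}]
  An infinite dimensional Banach space $X$ is \emph{Fraïssé} if for every $k \in \bN$ and $\eps>0$ there is $\delta>0$ with the following property: for every $k$-dimensional $E \subseteq X$ and every $\delta$-embedding $T\colon E \to X$, some automorphism $g$ of $X$ satisfies $\|g|_E - T\| < \eps$.
  It is \emph{stable Fraïssé} if $\delta$ can be chosen independently of $k$.
\end{dfn}

For the rest of the paper $X$ is a Fraïssé space, $\cU$ is a non principal ultrafilter on $\bN$, and $\fX = X_\cU$ is the ultrapower.
The following is essentially in \cite[Section~2]{FLMT}.

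\begin{lem}
  \label{lem:Ultrapower}
  \begin{enumerate}
  \item The space $\fX$ is Fraïssé, and is stable Fraïssé if $X$ is.
  \item \emph{(Homogeneity.)} Every embedding of a separable subspace of $\fX$ in $\fX$ extends to an automorphism of $\fX$.
  \item \emph{(Extension.)} If $Z$ is a separable normed space, finitely representable in $X$, then every embedding of a subspace of $Z$ in $\fX$ extends to an embedding of $Z$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $a_1,\ldots,a_k$ be a basis of $E \subseteq \fX$ and $T\colon E \to \fX$ a $\delta/2$-embedding.
  Choose representatives $a_i = (a_i^n)_n$ and $Ta_i = (c_i^n)_n$.
  For $\cU$-almost all $n$ the map $a_i^n \mapsto c_i^n$ is a $\delta$-embedding, and is therefore within $\eps$ of an automorphism $g_n$ of $X$.
  Then $g = (g_n)_n$ satisfies $\|g|_E - T\| \leq \eps$, whence (i).

  For (ii), let $(a_i)$ be linearly independent with dense span in the domain of the embedding $T$, and choose representatives as before.
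  Let $k(n)$ be the greatest $k \leq n$ for which some automorphism $g_n$ of $X$ satisfies $\|g_n a_i^n - c_i^n\| < 1/k$ for all $i \leq k$ (if there is none, let $g_n$ be the identity).
  Then $k(n) \to \infty$ along $\cU$, so $(g_n)_n$ extends $T$.

  Finally, $Z$ embeds in $\fX$ (see \cite{Heinrich}), so (iii) follows from (ii).
\end{proof}

For an infinite dimensional Banach space $Y$, let $p(Y)$ be the supremum of its types and $q(Y)$ the infimum of its cotypes.
We say that $Y$ is \emph{near Hilbert} if $p(Y) = q(Y) = 2$.
These indices are invariant under isomorphisms and ultrapowers.
If $Y$ is superreflexive then so are its dual and its ultrapowers, and $1 < p(Y) \leq q(Y) < \infty$.

\begin{fct}[Dvoretzky, Maurey and Pisier; see \cite{MS}]
  \label{fct:MaureyPisier}
  The spaces $\ell_2$, $\ell_{p(Y)}$ and $\ell_{q(Y)}$ are finitely representable in $Y$.
\end{fct}

In particular, $\ell_2$ embeds in $\fX$.

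\begin{fct}[Finet \cite{Finet}; see also {\cite[Section~IV.5]{DGZ}}]
  A superreflexive space whose automorphisms act transitively on the unit sphere is uniformly convex and uniformly smooth.
\end{fct}

Thus, when $X$ is superreflexive, both $\fX$ and $\fX^*$ are uniformly convex.
We then let $j\colon \fX \to \fX^*$ denote the \emph{duality map}, that is, the derivative of $\frac12\|\cdot\|^2$.
It is homogeneous, uniformly continuous on bounded sets, and satisfies $\|j(x)\| = \|x\|$ and $\langle j(x),x\rangle = \|x\|^2$.
Automorphisms act on $\fX^*$ by $gf = f \circ g^{-1}$, and $j(gx) = gj(x)$.
The number $\langle j(x),y\rangle$ can be calculated in any subspace containing $x$ and $y$.
In a Euclidean one, it is their inner product.

\section{On results of James, Lindenstrauss and Lima}
\label{sec:NonSuperreflexive}

We first deal with the case where $X$ is not superreflexive, using two classical theorems.

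\begin{fct}[James, Schäffer and Sundaresan; see {\cite[Part~4]{Beauzamy}}]
  \label{fct:James}
  If $Y$ is not superreflexive, then for all $n$ and $\eps>0$ its unit ball contains $z_1,\ldots,z_n$ such that $\bigl\| \sum_{i \leq k} z_i - \sum_{i>k} z_i \bigr\| > n-\eps$ for $1 \leq k \leq n$.
\end{fct}

\begin{fct}[Lindenstrauss {\cite[Theorem~6.1]{Lindenstrauss}}]
  \label{fct:Lindenstrauss}
  If any four pairwise intersecting closed balls in a Banach space $Y$ have a common point, then $Y^*$ is isometric to a space $L_1(\mu)$.
\end{fct}

\begin{dfn}
  A \emph{median} of $x$ and $y$ is a vector $z$ such that
  \begin{gather*}
    \|x\| = \|z\| + \|x-z\|, \qquad \|y\| = \|z\| + \|y-z\|, \\
    \|x-y\| = \|x-z\| + \|y-z\|.
  \end{gather*}
  A space \emph{has medians} if any two of its vectors have one.
\end{dfn}

\begin{lem}
  \label{lem:Medians}
  If $X$ is not superreflexive then $\fX$ has medians.
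\end{lem}
\begin{proof}
  In $\fX$ there are $z_1,\ldots,z_n$ as in Fact~\ref{fct:James} for which all the norms in question equal $n$.
  Considering norming functionals, we see that $\|\sum a_i z_i\| = \sum |a_i|$ whenever the sequence $(a_i)$ changes sign at most once.

  A centrally symmetric polygon is a sum of segments.
  Hence any polygonal norm on $\bR^2$ can be written as $\sum_{i \leq n} |\lambda_i(\cdot)|$, where $\lambda_i$ is a positive multiple of the functional $(\cos\theta_i,\sin\theta_i)$ and $0 \leq \theta_1 < \cdots < \theta_n < \pi$.
  Each sequence $(\lambda_i(x))_i$ changes sign at most once, so $Tx = \sum \lambda_i(x) z_i$ is an embedding of this plane in $\fX$.
  If $m_i$ is the middle one of the numbers $0,\lambda_i(x),\lambda_i(y)$, then by the triangle inequality $\sum m_i z_i$ is a median of $Tx$ and $Ty$.

  Now let $x,y$ lie in a plane $P \subseteq \fX$.
  Approximate the norm of $P$ by a sequence of polygonal norms, let $T_k\colon P \to \fX$ be the corresponding maps, and let $w_k$ be a median of $T_kx$ and $T_ky$.
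  The quotient of $P \oplus \bR$ by the kernel of the semi-norm $(a,t) \mapsto \lim_\cU \|T_k a + t w_k\|$ is finitely representable in $X$ and contains $P$.
  By extension it embeds in $\fX$ over $P$, and the image of $(0,1)$ is a median of $x$ and $y$.
\end{proof}

The next lemma belongs to Lima's theory of the $3.2$ intersection property \cite{Lima}.
We include a proof of the form we need.

\begin{lem}
  \label{lem:Lima}
  Let $Z$ be a Banach space with medians.
  Then $Z^*$ has medians.
  If in addition $\ell_\infty^3$ does not embed in $Z$, then $Z^{**}$ is isometric to a space $L_1(\mu)$.
\end{lem}
\begin{proof}
  Let $x_1+x_2+x_3+x_4 = 0$, and consider decompositions
  \begin{gather*}
    x_i = y_i + \sum_{l \neq i} z_{il}, \qquad z_{il} = -z_{li}, \qquad \|x_i\| = \|y_i\| + \sum_{l \neq i} \|z_{il}\|,
  \end{gather*}
  starting with $y_i = x_i$.
  At each step, choose $i \neq l$ for which $\Delta = \|y_i\|+\|y_l\|-\|y_i+y_l\|$ is greatest, and a median $z$ of $y_i$ and $-y_l$, so $\|z\| = \Delta/2$.
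  Replacing $y_i,y_l,z_{il},z_{li}$ with $y_i-z$, $y_l+z$, $z_{il}+z$, $z_{li}-z$ gives another decomposition, in which $\sum\|y_i\|$ has dropped by $\Delta$.
  The process therefore converges to a decomposition in which $\|y_i+y_l\| = \|y_i\|+\|y_l\|$ for all $i \neq l$.
  Since $\sum y_i = 0$, all the $y_i$ then have the same norm $\rho$.

  If $x_4 = 0$ then $\rho = 0$.
  If $\rho > 0$ then the three vectors $(y_1+y_l)/2\rho$, $l=2,3,4$, have norm one.
  So do all their signed sums, which are the vectors $\pm y_i/\rho$, and they therefore span a copy of $\ell_\infty^3$.

  Let $n = 3$, or let $n = 4$ and assume that $\ell_\infty^3$ does not embed in $Z$.
  Let $f_1,\ldots,f_n \in Z^*$ and $r_i \geq 0$ satisfy $\|f_i-f_l\| \leq r_i+r_l$.
  By the above, $\sum_{i \leq n} x_i = 0$ implies
  \begin{gather*}
    \sum f_i(x_i) = \sum_{i<l} (f_i-f_l)(z_{il}) \geq -\sum r_i\|x_i\|.
  \end{gather*}
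  Hence $x \mapsto \inf \bigl\{ \sum (f_i(x_i) + r_i\|x_i\|) : \sum x_i = x \bigr\}$ is finite and sublinear.
  Any linear functional $f$ below it satisfies $\|f-f_i\| \leq r_i$ for all $i$.
  For $n=3$, taking $f_3 = 0$ and radii such that $r_i+r_l = \|f_i-f_l\|$ for $i \neq l$, we obtain a median of $f_1$ and $f_2$.
  For $n=4$, apply Fact~\ref{fct:Lindenstrauss} to $Z^*$.
\end{proof}

\begin{prp}
  \label{prp:NonSuperreflexive}
  If $X$ is not superreflexive, then either $\ell_\infty$ is finitely representable in $X$, or $\fX^{**}$ is isometric to a space $L_1(\mu)$.
  In either case $\ell_1$ is finitely representable in $X$.
\end{prp}
\begin{proof}
  Both $\fX$ and $\fX^*$ have medians.
  If $\ell_\infty^3$ does not embed in $\fX$ then $\fX^{**}$ is an $L_1$-space.
  If it does not embed in $\fX^*$ then $\fX^{***}$ is an infinite dimensional $L_1$-space, whose dual contains every $\ell_\infty^n$.
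  By local reflexivity, it is therefore enough to show that $\ell_\infty^3$ cannot embed in both.

  Assume that $\ell_\infty^3 \subseteq \fX$, and that $f_1,f_2,f_3 \in \fX^*$ is a copy of the basis of $\ell_\infty^3$.
  Then $Q = (f_1,f_2,f_3)\colon \fX \to \ell_1^3$ is a contraction.
  Choose unit vectors $x_i$ with $f_i(x_i) > 1-\delta$, and define a contraction $s\colon \ell_1^3 \to \fX$ by $se_i = x_i$.
  Then $\|Qs - I\| \leq 2\delta$.
  Let $P \subseteq \ell_\infty^3$ be the plane of vectors with sum zero, and observe that $\iota x = x/2$ is an embedding of $P$ in $\ell_1^3$.
  Thus $s\iota$ is almost isometric, and for $\delta$ small enough there is an automorphism $g$ with $\|g|_P - s\iota\| < \eps$.
  The contraction $Qg$ is within $\eps+2\delta$ of $\iota$ on $P$.
  By compactness, $\iota$ extends to a contraction $T\colon \ell_\infty^3 \to \ell_1^3$.

  Let $\bone = (1,1,1)$ and $v_i = \bone - 2e_i = \frac13\bone + \frac23(\bone-3e_i)$.
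  Then $Tv_i = \frac13(T\bone + \bone) - e_i$.
  Since $\|v_i\|_\infty = 1$ and $\sum v_i = \bone$, we get
  \begin{gather*}
    3 \geq \sum \langle v_i,Tv_i\rangle = \tfrac13\langle \bone,T\bone\rangle + 4 \geq 4 - \tfrac13,
  \end{gather*}
  which is absurd.
\end{proof}

\section{Isotropic families}
\label{sec:Isotropic}

Let $H = \ell_2$, with basis $(e_i)$, norm $|\cdot|$ and inner product $(\cdot\,|\,\cdot)$.
Powers of $H$ carry the Hilbert norm.
We fix embeddings $J_1,J_2,J_3\colon H \to H$ with pairwise orthogonal ranges.

\subsection{Gaussian averaging}

\begin{dfn}
  A family of bounded operators $u_1,\ldots,u_m\colon H \to \fX$ is \emph{isotropic over} a subspace $B \subseteq \fX$ if, for each $b \in B$, the norm $\|b + \sum u_ih_i\|$ depends only on the Gram matrix of $h_1,\ldots,h_m$.
  \emph{Isotropic over $b$} means over $\bR b$, and \emph{isotropic} means over $0$.
\end{dfn}

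Each member of an isotropic family is a scalar multiple of an embedding.
Note that if the $h_i$ are pairwise orthogonal, then changing their signs does not change their Gram matrix.

Let $\gamma_1,\gamma_2,\ldots$ be independent isonormal processes on $H$.
Thus $\gamma_k(h)$ is a centred Gaussian variable of variance $|h|^2$, depending linearly on $h$.
To $h \in H$ we associate the random vectors
\begin{gather*}
  \Gamma_n h = n^{-1/2} \sum_{k \leq n} \gamma_k(h)e_k \in H.
\end{gather*}
The following is a form of Milman's concentration argument for Dvoretzky's Theorem (see \cite{MS,Pisier}).

\begin{lem}
  \label{lem:Average}
  Let $u_1,\ldots,u_m\colon H \to \fX$ be bounded operators and $B \subseteq \fX$ a separable subspace.
  Then there is a family $v_1,\ldots,v_m$, isotropic over $B$, such that
  \begin{gather}
    \label{eq:Average}
    \Bigl\| b + \sum v_ih_i \Bigr\|^2 = \lim_{n \to \cU} \bE \Bigl\| b + \sum u_i\Gamma_nh_i \Bigr\|^2, \qquad b \in B,\ h_i \in H.
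  \end{gather}
  The $v_i$ satisfy every linear relation which the $u_i$ do.
  Moreover, if $(u_i)_{i \in I}$ is already isotropic over $B_0 \subseteq B$, then $\|b + \sum_{I} v_ih_i\| = \|b + \sum_{I} u_ih_i\|$ for all $b \in B_0$ and $h_i \in H$.
\end{lem}
\begin{proof}
  For $z = (b,\bar h)$ in $Z = B \oplus H^m$, let $N_n(z) = \|b + \sum u_i\Gamma_nh_i\|$ and $N(z) = \lim_\cU (\bE N_n(z)^2)^{1/2}$.
  Then $N$ is a continuous semi-norm on $Z$ extending the norm of $B$.
  It depends on $\bar h$ only through its Gram matrix, since this matrix determines the joint law of the $\Gamma_nh_i$.

  Let $F \subseteq Z$ be finite dimensional, and let $K \subseteq H$ be a subspace of finite dimension $d$ containing all the $h_i$ which occur in $F$.
  On $K$, the map $\Gamma_n$ is $n^{-1/2}$ times an $n \times d$ standard Gaussian matrix.
  For $z \in F$, the variable $N_n(z)$ is an $O(n^{-1/2})$-Lipschitz function of this matrix, so its variance is $O(1/n)$ by the Gaussian Poincaré inequality.
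  Thus $N_n(z) \to N(z)$ in probability along $\cU$.
  By the law of large numbers, $\|\Gamma_n|_K\| \leq 2$ with probability tending to one, and on this event $N_n$ is Lipschitz on $F$ with a constant independent of $n$.
  Using finite nets, we find instances of $N_n$ arbitrarily close to $N$, uniformly on the unit ball of $F$.
  It follows that $Z/\ker N$ is finitely representable in $\fX$, hence in $X$.
  By extension it embeds in $\fX$ over $B$, which defines the $v_i$.

  The assertion on linear relations follows from \eqref{eq:Average}.
  For the moreover part, $\|b + \sum_I u_ih_i\|$ is a continuous function of the Gram matrix (use its square root to choose the vectors), and the Gram matrix of the $\Gamma_nh_i$ tends in probability to that of the $h_i$.
\end{proof}

We refer to the passage from $\bar u$ to $\bar v$ as \emph{averaging over $B$}.

\subsection{Anticommuting symmetries}

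Our main technical lemma says that no vector can tell apart two halves of a Euclidean subspace, if it is invariant under the rotations of each half.

\begin{lem}
  \label{lem:Main}
  Assume that $X$ is superreflexive.
  Let $w\colon H^2 \to \fX$ be a scalar multiple of an embedding, and let $b \in \fX$ be such that $\|b+w(h,k)\|$ depends only on $|h|$ and $|k|$.
  Then it depends only on $|h|^2+|k|^2$.
\end{lem}
\begin{proof}
  We may assume that $w$ is an embedding.
  Fix $r>0$, and for $t \in [0,1]$ let
  \begin{gather*}
    \varphi(t) = \|b+w(h,k)\|^2, \qquad \text{where } |h|^2 = tr^2,\ |k|^2 = (1-t)r^2.
  \end{gather*}
  Then $\varphi$ is continuous, and differentiable on $(0,1)$.
  We fix $t \in (0,1)$ and show that $\varphi'(t) = 0$.

  Choose $\tau>0$ with $t \pm \tau \in [0,1]$, and define an embedding $A\colon H^2 \to H^2$ by
  \begin{gather*}
    A(h,k) = \bigl( \sqrt{t+\tau}\,J_1h + \sqrt{t-\tau}\,J_2k,\ \sqrt{1-t-\tau}\,J_1h + \sqrt{1-t+\tau}\,J_2k \bigr).
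  \end{gather*}
  For every $\lambda \in \bR$, the norm $\|\lambda b + wA(h,k)\|$ depends only on $|h|$ and $|k|$.
  When $|h|^2+|k|^2 = r^2$ we have
  \begin{gather*}
    \|b+wA(h,k)\|^2 = \varphi\bigl( t + \tau(|h|^2-|k|^2)/r^2 \bigr).
  \end{gather*}

  Let $m \in \bN$ and $d = 2^m$.
  For $1 \leq i \leq m$, consider the usual generators of a Clifford algebra,
  \begin{gather*}
    S_i = \begin{pmatrix} 1&0\\0&-1 \end{pmatrix}^{\otimes(i-1)} \otimes \begin{pmatrix} 0&1\\1&0 \end{pmatrix} \otimes \begin{pmatrix} 1&0\\0&1 \end{pmatrix}^{\otimes(m-i)}.
  \end{gather*}
  These are symmetric $d \times d$ matrices of trace zero, and $(\sum a_iS_i)^2 = (\sum a_i^2)I$ for all $a_i \in \bR$.
  Each $S_i$ acts on $H^d$ as an orthogonal symmetry whose two eigenspaces are infinite dimensional, and these identify $H^d$ with $H^2$.

  Fix an embedding $u\colon H^d \to \fX$.
  By homogeneity, some automorphism carries $wA$ to $u$ under the $i$th identification.
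  Let $b_i$ be the image of $b$.
  Then $\|b_i\| = \|b\|$ and
  \begin{gather}
    \label{eq:bi}
    \|b_i+uz\|^2 = \varphi\bigl( t + \tau(S_iz\,|\,z)/r^2 \bigr), \qquad z \in H^d,\ |z| = r.
  \end{gather}
  More generally, $\|\lambda b_i + uz\|$ depends only on $\lambda$, $|z|^2$ and $(S_iz\,|\,z)$, and the last two are functions of the Gram matrix of $z = (z_1,\ldots,z_d)$.
  So $u$, viewed as a family of $d$ operators, is isotropic over each $b_i$ separately.
  Averaging over the span $B$ of $b_1,\ldots,b_m$, we may assume that $u$ is isotropic over $B$.
  It is still an embedding, and \eqref{eq:bi} still holds, by the moreover part of Lemma~\ref{lem:Average}.

  Now fix $z \in H^d$ with Gram matrix $(r^2/d)I$, and let $y = uz$ and $y_i = uS_iz$.
  For any $d \times d$ matrix $C$, the Gram matrix of $Cz$ is $(r^2/d)CC^{\mathsf T}$, and $(Cz\,|\,z) = (r^2/d)\tr C$.
  Consequently, for $b' \in B$, the norm $\|b'+\sum a_iy_i\|$ depends only on $b'$ and $\sum a_i^2$.
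  By homogeneity, for every $\sigma \in \{\pm1\}^m$ there is an automorphism $g_\sigma$ which fixes $B$ pointwise and sends each $y_i$ to $\sigma_iy_i$.

  On the other hand, $(S_iz\,|\,z) = 0$.
  Applying \eqref{eq:bi} to $\cos\theta\,S_iz + \sin\theta\,z$ gives
  \begin{gather*}
    \|b_i + \cos\theta\,y_i + \sin\theta\,y\|^2 = \varphi(t+\tau\sin2\theta).
  \end{gather*}
  Differentiating at $\theta = 0$ and at $\theta = \pi$, we obtain
  \begin{gather*}
    \langle j(b_i \pm y_i),y\rangle = \pm c, \qquad \text{where } c = \tau\varphi'(t).
  \end{gather*}
  Let $f_i = j(b_i+y_i)$.
  Then $\langle f_i,g_\sigma y\rangle = \langle j(b_i+\sigma_iy_i),y\rangle = \sigma_ic$.
  Therefore
  \begin{gather*}
    \Bigl\| \sum_{i \leq m} \sigma_if_i \Bigr\| \geq m|c|/r \quad \text{for all } \sigma, \qquad \text{while} \quad \|f_i\| \leq \|b\|+r.
  \end{gather*}
  Since $m$ is arbitrary and $\fX^*$ has type greater than one, $c = 0$.
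\end{proof}

\subsection{Even exponents}

Our first application uses the observation, going back to Rudin \cite{Rudin}, that for even $p$ the $L_p$ norm records only finitely many moments.

\begin{prp}
  \label{prp:Even}
  If $X$ is superreflexive and $p \in \{4,6,8,\ldots\}$, then $\ell_p$ is not finitely representable in $X$.
\end{prp}
\begin{proof}
  Otherwise every separable $L_p$-space embeds in $\fX$.
  Let $\zeta$ be a random variable which is zero with probability $\frac12$, and otherwise uniform on $[0,1]$.
  Gaussian quadrature provides a variable $\zeta'$ with finitely many values, all in $(0,1)$, which has the same moments as $\zeta$ up to order $p/2$.
  Say $\zeta' \geq c > 0$.
  Taking both variables independent of the $\gamma_i$, we consider two configurations in $L_p$:
  \begin{align*}
    uh & = \sqrt{\zeta}\,\gamma_1(h), & vh & = \gamma_2(h), & b & = \bone_{\{\zeta=0\}}; \\
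    u'h & = \sqrt{\zeta'}\,\gamma_1(h), & v'h & = \gamma_2(h), & v''h & = \sqrt{\zeta'-c}\,\gamma_3(h).
  \end{align*}
  Let $\kappa$ be the $p$th moment of a standard Gaussian variable.
  Then
  \begin{gather*}
    \|uh+vk\|^p = \kappa\,\bE\bigl( \zeta|h|^2+|k|^2 \bigr)^{p/2} = \|u'h+v'k\|^p.
  \end{gather*}
  By homogeneity we may embed the two configurations in $\fX$ so that $u = u'$ and $v = v'$.
  Now $(u,v)$ is isotropic over $b$, and $(u,v,v'')$ is isotropic.
  After averaging over $b$, which changes the norms in neither configuration, $(u,v,v'')$ is isotropic over $b$.

  Let $w(h,k) = uJ_1h + \sqrt c\,vJ_2k + v''J_3k$.
  Calculating in the second configuration, $\|w(h,k)\|^p = \kappa\,\bE\bigl( \zeta'|h|^2+\zeta'|k|^2 \bigr)^{p/2}$, so $w$ is a multiple of an embedding.
  By isotropy, $\|b+w(h,k)\|$ depends only on $|h|$ and $|k|$.
  Lemma~\ref{lem:Main}, isotropy and convexity now give
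  \begin{gather*}
    \|b+uJ_1h\| = \|b+\sqrt c\,vJ_2h \pm v''J_3h\| \geq \|b+\sqrt c\,vJ_2h\|.
  \end{gather*}
  Both ends can be calculated in the first configuration.
  The $p$th power of the left hand side is $\frac12 + O(|h|^p)$, while that of the right hand side is at least $\frac12\bE(1+\sqrt c\,\gamma_2(h))^p \geq \frac12(1+c|h|^2)$.
  This is impossible for small $h \neq 0$.
\end{proof}

\begin{cor}
  For $p = 4,6,8,\ldots$, the space $L_p[0,1]$ has no equivalent Fraïssé norm.
\end{cor}
\begin{proof}
  Any renorming $Y$ is superreflexive with $q(Y) = p$, so Fact~\ref{fct:MaureyPisier} applies.
\end{proof}

\section{Near Hilbert spaces}
\label{sec:NearHilbert}

In this section $X$ is assumed to be near Hilbert.
By Proposition~\ref{prp:NonSuperreflexive} it is superreflexive, so Lemma~\ref{lem:Main} is available.

\subsection{The Pythagorean identity}

\begin{lem}
  \label{lem:Pythagoras}
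  If $(u,v)$ is isotropic and $h,k \in H$ are orthogonal, then $\|uh+vk\|^2 = \|uh\|^2+\|vk\|^2$.
\end{lem}
\begin{proof}
  Assume not.
  Then $uh$ and $vk$ are non zero, and so is $\|uh+vk\| = \|uh-vk\|$.
  Rescaling, we may assume that $|h| = |k| = \|uh+vk\| = 1$.
  Let $\alpha = \|u\|$ and $\beta = \|v\|$, so $\alpha^2+\beta^2 \neq 1$.
  For arbitrary $h,k \in H$ we may write $\|uJ_1h+vJ_2k\| = N(|h|,|k|)$, where $N(s,s) = s$.
  In particular, $uJ_1+vJ_2$ is an embedding.

  Call an isotropic family of non zero operators $w_1,\ldots,w_m$ \emph{normalised} if $\|\sum w_ie_i\| = 1$.
  We claim that, given one, there is a normalised family of $m+1$ operators whose norms are
  \begin{gather*}
    \|w_1\|,\ \ldots,\ \|w_{m-1}\|,\ \alpha\|w_m\|,\ \beta\|w_m\|.
  \end{gather*}
  Indeed, some automorphism carries $uJ_1+vJ_2$ to $w_m/\|w_m\|$.
  We may therefore write $w_m = a+a'$, where $\|ah+a'k\| = \|w_m\|N(|h|,|k|)$ for all $h,k$.
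  Each of the families $(w_1,\ldots,w_m)$ and $(a,a')$ is isotropic, so after averaging we may assume that their union is.
  Let $I_0,I_1,I_2\colon H \to H$ be embeddings whose ranges are orthogonal to one another and to $e_1,\ldots,e_{m-1}$, and let
  \begin{gather*}
    b = \sum_{i<m} w_ie_i, \qquad w(h,k) = a(I_0h+I_1k) + a'(I_0h+I_2k).
  \end{gather*}
  Then $\|w(h,k)\|^2 = \|w_m\|^2(|h|^2+|k|^2)$, and by isotropy $\|b+w(h,k)\|$ depends only on $|h|$ and $|k|$.
  By Lemma~\ref{lem:Main}, comparing $(0,e_1)$ with $(e_1,0)$,
  \begin{gather*}
    \|b+aI_1e_1+a'I_2e_1\| = \|b+w_mI_0e_1\| = 1.
  \end{gather*}
  So $(w_1,\ldots,w_{m-1},a,a')$ is normalised, which proves the claim.

  The order of the family is immaterial, so the claim can be applied to any of its members.
  Starting with a single embedding and splitting every member $n$ times over, we obtain $2^n$ vectors $x_i = w_ie_i$ such that
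  \begin{gather*}
    \Bigl\| \sum \pm x_i \Bigr\| = 1 \ \text{ for all signs}, \qquad \sum \|x_i\|^q = (\alpha^q+\beta^q)^n \ \text{ for all } q.
  \end{gather*}
  If $\alpha^2+\beta^2<1$ then $\alpha^q+\beta^q<1$ for some $q<2$, and $\fX$ does not have type $q$.
  If $\alpha^2+\beta^2>1$ then $\alpha^q+\beta^q>1$ for some $q>2$, and $\fX$ does not have cotype $q$.
  Either contradicts our assumption on $X$.
\end{proof}

For subspaces $A,B \subseteq \fX$, write $A \perp B$ if $\|a+b\|^2 = \|a\|^2+\|b\|^2$ for all $a \in A$ and $b \in B$.

\begin{cor}
  \label{cor:Orthogonal}
  \begin{enumerate}
  \item If $(u,v)$ is isotropic and $h \in H$, then $uh$ and $vh$ span a Euclidean subspace.
  \item For every separable subspace $B \subseteq \fX$ there is an infinite dimensional Euclidean $V \subseteq \fX$ such that $V \perp B$.
  \end{enumerate}
\end{cor}
\begin{proof}
  Applying Lemma~\ref{lem:Pythagoras} to both sides of
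  \begin{gather*}
    (u+v)e_1+(u-v)e_2 = u(e_1+e_2)+v(e_1-e_2)
  \end{gather*}
  gives $\|u+v\|^2+\|u-v\|^2 = 2\|u\|^2+2\|v\|^2$.
  Any two linear combinations of $u$ and $v$ form an isotropic pair as well.
  So the parallelogram law holds on the span of $uh$ and $vh$, whence (i).

  For (ii), averaging gives an embedding $u\colon H \to \fX$ which is isotropic over $B$.
  Let $b \in B$.
  By homogeneity $b$ lies in a copy of $\ell_2$, so there is an embedding $v\colon H \to \fX$ with $vH \perp \bR b$.
  Average $(u,v)$ over $b$ to obtain $(u',v')$.
  By Lemma~\ref{lem:Pythagoras}, $w(h,k) = u'J_1h+v'J_2k$ is an embedding, so Lemma~\ref{lem:Main} yields
  \begin{gather*}
    \|b+uh\|^2 = \|b+u'J_1h\|^2 = \|b+v'J_2h\|^2 = \|b+vh\|^2 = \|b\|^2+|h|^2.
  \end{gather*}
  Thus $V = uH$ will do.
\end{proof}

\subsection{The duality map}

We need Pisier's $K$-convexity theorem in its Gaussian form.

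\begin{fct}[{\cite[Chapter~2]{Pisier}}]
  \label{fct:KConvex}
  Let $Y$ have type greater than one.
  Then there is $K$ such that, for every standard Gaussian vector $G = (G_1,\ldots,G_n)$ and every square integrable $Y$-valued function $f$ of $G$,
  \begin{gather*}
    \bE \Bigl\| \sum G_i\,\bE[G_if] \Bigr\|^2 \leq K^2\,\bE\|f\|^2.
  \end{gather*}
\end{fct}

\begin{lem}
  \label{lem:Linear}
  The map $j\colon \fX \to \fX^*$ is linear on every finite dimensional Euclidean subspace of $\fX$.
\end{lem}
\begin{proof}
  For a Euclidean $W \subseteq \fX$ of dimension $n$, let $G_W$ be a standard Gaussian vector in $W$, and define a linear map $\xi_W\colon W \to \fX^*$ by
  \begin{gather*}
    \xi_W(x) = \bE\bigl[ (G_W\,|\,x)\,j(G_W) \bigr].
  \end{gather*}
  Then $\langle \xi_W(x),x\rangle = \|x\|^2$ and $\xi_{\bR x}(x) = j(x)$.
  For every automorphism $g$ we have $\xi_{gW}(gx) = g\xi_W(x)$.
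  By homogeneity, $\|\xi_W(x)\| = K_n\|x\|$, where $K_n \geq 1$ depends only on $n$.
  Fact~\ref{fct:KConvex}, applied to $Y = \fX^*$ and $f = j(G_W)$, shows that the $K_n$ are bounded.

  Let $y \in \fX$, and let $V \perp W+\bR y$ be Euclidean and finite dimensional.
  Then $W+V$ is Euclidean, and $\langle j(w+v),y\rangle = \langle j(w),y\rangle$ for $w \in W$ and $v \in V$.
  Hence
  \begin{gather}
    \label{eq:Consistent}
    \langle \xi_{W+V}(x),y\rangle = \langle \xi_W(x),y\rangle, \qquad x \in W.
  \end{gather}

  We claim that there are $\eta_n \to 0$ such that $\|\xi_W(x)-\xi_{W'}(x)\| \leq \eta_n$ whenever $W \subseteq W'$ are Euclidean and finite dimensional, $\dim W = n$, and $x \in W$ is a unit vector.
  Let $y$ be the unique unit vector with $\langle \xi_W(x),y\rangle = K_n$.
  By Corollary~\ref{cor:Orthogonal} there is a Euclidean $V \perp W+\bR y$ of dimension $\dim W'-n$.
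  Some automorphism fixes $W$ pointwise and carries $W+V$ onto $W'$.
  It fixes $\xi_W(x)$, and therefore $y$, so \eqref{eq:Consistent} gives $\langle \xi_{W'}(x),y\rangle = K_n$.
  Thus $(K_n)$ is non decreasing, with a finite limit $K_\infty$.
  The functionals $\xi_W(x)$ and $\xi_{W'}(x)$ have norm at most $K_\infty$, while their sum has norm at least $2K_n$.
  The claim follows by the uniform convexity of $\fX^*$.

  Now let $y \in \fX$ be any unit vector, and take a Euclidean $V \perp W+\bR y$ of dimension $n$.
  By \eqref{eq:Consistent}, applied to $\bR x$ in place of $W$, we have $\langle \xi_{\bR x+V}(x),y\rangle = \langle j(x),y\rangle$.
  Both $W$ and $\bR x+V$ are contained in $W+V$, so $|\langle \xi_W(x)-j(x),y\rangle| \leq \eta_n+\eta_{n+1}$.
  In other words, on the unit sphere of $W$ the map $j$ is within $\eta_n+\eta_{n+1}$ of a linear map.
  To conclude, observe that a finite dimensional Euclidean subspace is contained in others of arbitrarily large dimension.
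\end{proof}

\begin{thm}
  \label{thm:NearHilbert}
  Every near Hilbert real Fraïssé Banach space is isometric to a Hilbert space.
\end{thm}
\begin{proof}
  It is enough to show that $\langle j(x),y\rangle = \langle j(y),x\rangle$ for all unit vectors $x,y \in \fX$.
  Indeed, $\langle j(x),y\rangle$ is then a symmetric bilinear form inducing the norm.

  We construct automorphisms $g_i$ such that each of the sequences $x_i = g_ix$ and $y_i = g_iy$ is an orthonormal basis of a Euclidean subspace.
  Let $g_1$ be the identity.
  Given $g_1,\ldots,g_n$, let $A$ and $C$ be the spans of $x_1,\ldots,x_n$ and of $y_1,\ldots,y_n$, respectively.
  By Corollary~\ref{cor:Orthogonal} there are a unit vector $x_{n+1}$ with $\bR x_{n+1} \perp A+C$, and an $n$-dimensional Euclidean $V \perp \bR x+\bR y$.
  By homogeneity there is an automorphism $g_{n+1}$ sending $x$ to $x_{n+1}$ and $V$ onto $C$.
  Then $y_{n+1} = g_{n+1}y$ satisfies $\bR y_{n+1} \perp C$, as required.

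  Define embeddings $u,v\colon H \to \fX$ by $ue_i = x_i$ and $ve_i = y_i$, and average them to obtain an isotropic pair $(u',v')$.
  Fix a unit vector $h \in H$.
  By \eqref{eq:Average}, the convex functions $F_n(t) = \bE\|u\Gamma_nh+tv\Gamma_nh\|^2$ converge along $\cU$ to the differentiable function $F(t) = \|u'h+tv'h\|^2$, so $F_n'(0) \to F'(0)$.
  By Lemma~\ref{lem:Linear},
  \begin{gather*}
    \tfrac12F_n'(0) = \bE\bigl\langle j(u\Gamma_nh),v\Gamma_nh\bigr\rangle = \frac1n\sum_{i \leq n} \langle j(x_i),y_i\rangle = \langle j(x),y\rangle.
  \end{gather*}
  Hence $\langle j(x),y\rangle = \langle j(u'h),v'h\rangle$.
  In the same way, $\langle j(y),x\rangle = \langle j(v'h),u'h\rangle$.
  The two are equal, since $u'h$ and $v'h$ span a Euclidean subspace by Corollary~\ref{cor:Orthogonal}.
\end{proof}

\begin{cor}
  Every equivalent Fraïssé norm on a real Hilbert space is Euclidean.
  A near Hilbert space which is not isomorphic to a Hilbert space has no equivalent Fraïssé norm.
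\end{cor}

\section{Stable Fraïssé spaces}
\label{sec:Stable}

We no longer assume that $X$ is near Hilbert.
Stability will be used to compare a Rademacher sequence with a small random sample of it.
For $1 \leq p < \infty$, let $R_n$ denote $\bR^n$, viewed as a subspace of $L_p(\{\pm1\}^n)$ by identifying $a$ with the function $\omega \mapsto a\cdot\omega$.
Let $L_p^N = L_p(\{1,\ldots,N\})$.
Both sets carry the uniform probability measure.
The following is a simple instance of Schechtman's empirical method \cite{Schechtman}.

\begin{lem}
  \label{lem:Sample}
  For every $\delta>0$ there is $C = C(p,\delta)$ such that, for every $n$, there are $N \leq Cn^{p+1}$ and $\omega^1,\ldots,\omega^N \in \{\pm1\}^n$ for which $Ta = (a\cdot\omega^s)_{s \leq N}$ is a $\delta$-embedding of $R_n$ in $L_p^N$.
\end{lem}
\begin{proof}
  Choose the $\omega^s$ independently and uniformly.
  If $\|a\| = 1$ then $|a\cdot\omega|^p \leq C_pn^{p/2}$, by the Cauchy--Schwarz and Khintchine inequalities.
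  By Hoeffding's inequality, $\bigl|\|Ta\|^p-1\bigr| > \theta$ with probability at most $2\exp(-c_p\theta^2N/n^p)$.
  Take a union bound over a $\theta$-net of the unit sphere of size at most $(3/\theta)^n$, with $\theta$ small in terms of $\delta$.
\end{proof}

Assume now that $X$ is stable Fraïssé and that $\ell_p$ is finitely representable in $X$.
We may then view $L_p(\{\pm1\}^n)$ and $L_p^N$ as subspaces of $\fX$.
Given $\eps>0$, for all small enough $\delta$ and for \emph{all} $n$, the map $T$ of Lemma~\ref{lem:Sample} satisfies
\begin{gather}
  \label{eq:Close}
  \|u-T\| < \eps,
\end{gather}
where $u\colon R_n \to \fX$ is the restriction of some automorphism of $\fX$.

\begin{prp}
  \label{prp:NotEven}
  Let $X$ be stable Fraïssé and superreflexive, and let $p \in (1,\infty)$ not be an even integer.
  Then $\ell_p$ is not finitely representable in $X$.
\end{prp}
\begin{proof}
  Assume it is.
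  There are $r \in (1,2]$ and $\tau$ such that $\bE\|\sum\pm f_i\|^r \leq \tau^r\sum\|f_i\|^r$ for all $f_i \in \fX^*$.
  Let $r'$ be the conjugate exponent, and fix an odd $k$ with $2k/r' > p+1$.

  Let $\psi(s) = |s|^{p-1}\sgn s$, and let $\eta$ be uniformly distributed on $\{\pm1\}^k$.
  Since both $\psi$ and $k$ are odd, for $t \in \bR^k$ we have
  \begin{gather*}
    c(t) := \bE\Bigl[ \eta_1\cdots\eta_k\,\psi\Bigl( \sum\eta_it_i \Bigr) \Bigr] = \bE\Bigl[ \eta_2\cdots\eta_k\,\psi\Bigl( t_1+\sum_{i \geq 2}\eta_it_i \Bigr) \Bigr].
  \end{gather*}
  Up to a constant factor, the right hand side is the general iterated difference of order $k-1$ of $\psi$.
  As $\psi$ is continuous and is not a polynomial, it does not vanish identically.
  Fix $t$ with $c = c(t) \neq 0$, scaled so that $\bE|\sum\eta_it_i|^p = 1$.

  Let $n = km$, and divide $\{1,\ldots,n\}$ into $k$ blocks of size $m$.
  Let $\alpha = (\alpha_1,\ldots,\alpha_k)$ range over the $D = m^k$ choices of one index in each block.
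  With $T$ and $u$ as in \eqref{eq:Close}, define
  \begin{gather*}
    a_{\alpha,\eta} = \sum_{i \leq k}\eta_it_ie_{\alpha_i} \in R_n, \qquad
    f_\alpha = \bE\bigl[ \eta_1\cdots\eta_k\,j(ua_{\alpha,\eta}) \bigr] \in \fX^*, \\
    x_\alpha = (\omega^s_{\alpha_1}\cdots\omega^s_{\alpha_k})_{s \leq N} \in L_p^N \subseteq \fX.
  \end{gather*}
  Both $a_{\alpha,\eta}$ and $x_\alpha$ are unit vectors.
  The $D \times D$ matrix $M = (\langle f_\alpha,x_\beta\rangle)$ has rank at most $N$.
  We shall estimate its trace from below and its Hilbert--Schmidt norm from above.

  For $x,y \in L_p^N$ we have $\langle j(y),x\rangle = \|y\|^{2-p}\frac1N\sum_s\psi(y(s))x(s)$.
  For each $s$, the substitution $\eta_i \mapsto \omega^s_{\alpha_i}\eta_i$ shows that
  \begin{gather*}
    \bE\bigl[ \eta_1\cdots\eta_k\,\psi\bigl( (Ta_{\alpha,\eta})(s) \bigr) \bigr]\,x_\alpha(s) = c.
  \end{gather*}
  Now $Ta_{\alpha,\eta}$ has norm within $\delta$ of one and lies within $\eps$ of $ua_{\alpha,\eta}$, and $j$ is uniformly continuous on bounded sets.
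  We may therefore fix $\eps$, and then $\delta$, independently of $m$, so that $|\langle f_\alpha,x_\alpha\rangle - c| \leq |c|/2$ for all $\alpha$.
  Thus $|\tr M| \geq |c|D/2$.

  Each $\sigma \in \{\pm1\}^n$ acts isometrically on $R_n$ by changing signs.
  By homogeneity there is an automorphism $g_\sigma$ with $g_\sigma u = u\sigma$, and then $g_\sigma f_\alpha = \sigma_{\alpha_1}\cdots\sigma_{\alpha_k}f_\alpha$.
  Averaging over $\sigma$, and applying the type inequality once for each block, we obtain for all scalars $\lambda_\alpha$:
  \begin{gather*}
    \Bigl\| \sum\lambda_\alpha f_\alpha \Bigr\|^r = \bE_\sigma\Bigl\| \sum\sigma_{\alpha_1}\cdots\sigma_{\alpha_k}\lambda_\alpha f_\alpha \Bigr\|^r \leq \tau^{kr}\sum|\lambda_\alpha|^r.
  \end{gather*}
  By duality, each column of $M$ has $\ell_{r'}$ norm at most $\tau^k$.
  By Hölder's inequality, $\|M\|_{HS}^2 \leq \tau^{2k}D^{2-2/r'}$.

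  Since $M$ has rank at most $N$, we have $(\tr M)^2 \leq N\|M\|_{HS}^2$.
  Hence
  \begin{gather*}
    \frac{c^2}{4\tau^{2k}}\,m^{2k/r'} \leq N \leq C(km)^{p+1},
  \end{gather*}
  which fails for large $m$.
\end{proof}

\begin{prp}
  \label{prp:L1}
  If $X$ is stable Fraïssé, then $\fX^{**}$ is not isometric to a space $L_1(\mu)$.
\end{prp}
\begin{proof}
  Otherwise $\fX \subseteq L_1(\mu)$, and $\ell_1$ is finitely representable in $X$.
  Take $p = 1$ and $\eps = \frac12$ in \eqref{eq:Close}, so $N \leq Cn^2$.
  An embedding of a finite dimensional $L_1$-space in $L_1(\mu)$ sends the atoms to disjointly supported functions.
  Let $\phi_s$ be the sign of the image of the $s$th atom of $L_1^N$.
  Then $\sum|\phi_s| \leq 1$, and $\langle\phi_s,y\rangle = y(s)/N$ for $y \in L_1^N$.
  Viewing each $\omega^s$ as a vector of $R_n$, we have $\sum_s\langle\phi_s,T\omega^s\rangle = n$ and
  \begin{gather*}
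    \Bigl| \sum_s\langle\phi_s,(u-T)\omega^s\rangle \Bigr| = \Bigl| \sum_{i \leq n}\Bigl\langle \sum_s\omega^s_i\phi_s,(u-T)e_i \Bigr\rangle \Bigr| \leq \frac n2.
  \end{gather*}
  On the other hand, $u$ extends to an embedding of $L_1(\{\pm1\}^n)$, which also sends atoms to disjointly supported functions.
  With $\omega$ uniform on $\{\pm1\}^n$, the usual bound on a maximum of sub-Gaussian variables gives
  \begin{gather*}
    \frac n2 \leq \sum_s\langle\phi_s,u\omega^s\rangle \leq \int\max_s|u\omega^s|\,d\mu = \bE\max_s|\omega^s\cdot\omega| \leq \sqrt{2n\log2N}.
  \end{gather*}
  This fails for large $n$.
\end{proof}

\begin{thm}
  \label{thm:Stable}
  Up to isometry, the separable real stable Fraïssé Banach spaces are exactly $\ell_2$ and the Gurarij space.
\end{thm}
\begin{proof}
  Both spaces are stable Fraïssé \cite[Examples~2.4 and~2.5]{FLMT}.
  Conversely, let $X$ be separable and stable Fraïssé.

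  Assume first that $X$ is superreflexive.
  By Propositions~\ref{prp:Even} and~\ref{prp:NotEven}, no $\ell_p$ with $1<p<\infty$ and $p \neq 2$ is finitely representable in $X$.
  By Fact~\ref{fct:MaureyPisier}, $X$ is near Hilbert, so by Theorem~\ref{thm:NearHilbert} it is isometric to $\ell_2$.

  If $X$ is not superreflexive, then $\ell_\infty$ is finitely representable in $X$ by Propositions~\ref{prp:NonSuperreflexive} and~\ref{prp:L1}.
  The only separable Fraïssé space with this property is the Gurarij space \cite[Proposition~2.13]{FLMT}.
\end{proof}

\begin{qst}
  The proof of Lemma~\ref{lem:Main} uses the fact that $\sum a_iS_i$ is a multiple of an isometry, which fails for complex coefficients.
  Do Theorems~\ref{thm:NearHilbert} and~\ref{thm:Stable} hold for complex Banach spaces?
\end{qst}

\end{document}
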